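\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\title{Maximal estimates for averages over variable hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study maximal averages over families of hypersurfaces which vary from point to point and depend on any number of parameters. For real analytic families of constant rank, we find the necessary and sufficient condition for boundedness on some $L^p$ with $p<\infty$. The sufficiency holds for smooth families, and it removes the curvature hypothesis from the variable coefficient theorem of Sogge and Stein. On every homogeneous group, we determine all real analytic hypersurfaces whose maximal operator is bounded on some $L^p$, and we prove an analogue of Stein's conjecture.
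\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, let $Q_0=[0,1]^{n-1}$, and let $X\subset\R^d$ and $T\subset\R^m$ be closed cubes. Given a real function $\phi$ which is smooth near $X\times T\times Q_0$, we write $z=(x,t)$ and $\phi_z=\phi(z,\cdot)$. To each $x\in X$ we attach the graphs of the functions $\phi_{x,t}$, $t\in T$. The associated maximal operator is
\[
\fM f(x)=\sup_{t\in T}\int_{Q_0}|f(u,\phi_{x,t}(u))|\,du,\qquad f\in C_c(\R^n).
\]

The model case is that of the translates and dilates of one hypersurface. For the sphere, the $L^p$ bounds are due to Stein \cite{S} and Bourgain \cite{B}. Sogge and Stein \cite{SS1} obtained a bound for large $p$ when the Gaussian curvature has only zeros of finite order. Recently Oh \cite{O} showed that it is enough for the hypersurface to be of finite type. He also proved Stein's conjecture that Fourier decay of order $1/2$ gives boundedness for $p>2$.

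For hypersurfaces which vary with $x$, the known results rest on curvature assumptions. When $d=n\ge3$ and $m=1$, Sogge and Stein \cite{SS2} proved a bound for large $p$ under a finite order vanishing condition on the rotational curvature
\[
\det(\nabla_x\phi,\partial_{u_1}\nabla_x\phi,\dots,\partial_{u_{n-1}}\nabla_x\phi).
\]
In the plane, Sogge \cite{So} obtained the range $p>2$ when the rotational curvature does not vanish and $\nabla_z\phi$, $\partial_u\nabla_z\phi$, $\partial_u^2\nabla_z\phi$ are linearly independent. The latter is the cinematic curvature condition. Multi-parameter forms of it for planar curves were studied by Lee--Lee--Oh \cite{LLO}, Chen--Guo--Yang \cite{CGY} and Zahl \cite{Z}. Besicovitch and Nikodym sets show that some hypothesis is needed, which leads to the following question.

\begin{problem}
For which families is $\fM$ bounded from $L^p(\R^n)$ to $L^p(X)$ for some $p<\infty$?
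\end{problem}

Chen and Guo \cite{CG} answered this for translation invariant, real analytic, one-parameter families of planar curves, and they also found the sharp exponent. To our knowledge, no necessary and sufficient condition has been available in higher dimensions or for variable coefficients.

We show that the relevant quantity is the \emph{rank}
\[
r(z,u)=\dim\operatorname{span}\{\nabla_z\partial_u^\beta\phi(z,u):\beta\in\mathbb N_0^{n-1}\}.
\]
If $\phi$ is real analytic, $r$ is independent of $u$. It is then the number of linearly independent functions among $\partial_{z_1}\phi_z,\dots,\partial_{z_{d+m}}\phi_z$.

\begin{thm}\label{thm:rank}
Let $m\ge1$.
\begin{enumerate}
\item[(i)] If $r\ge m+2$ on $X\times T\times Q_0$, then $\fM$ is bounded from $L^p(\R^n)$ to $L^p(X)$ for all sufficiently large $p$.
\item[(ii)] Suppose that $\phi$ is real analytic, that $r\le m+1$ on $X\times T\times Q_0$, and that the functions $\partial_{t_1}\phi_z,\dots,\partial_{t_m}\phi_z$ are linearly independent for some $z$. Then $\fM$ is unbounded for every $p<\infty$.
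\end{enumerate}
\end{thm}

The last assumption in (ii) only says that no parameter is redundant. So Theorem \ref{thm:rank} solves the Problem for analytic families of constant rank, in every dimension and with any number of parameters. If the rotational curvature vanishes to finite order in $u$, then $r\ge n$. Part (i) also allows it to vanish identically.

A first order assumption yields the range $p>2$, which is optimal for circles. In particular, Sogge's cinematic curvature condition may be relaxed to a condition of finite type.

\begin{thm}\label{thm:p>2}
Let $m=1$. Suppose that at each point of $X\times T\times Q_0$ we have $r\ge3$, and that $\nabla_z\phi$ and $\partial_{u_j}\nabla_z\phi$ are linearly independent for some $j$. Then $\fM$ is bounded from $L^p(\R^n)$ to $L^p(X)$ for $p>2$.
\end{thm}

Natural families of constant rank arise on a homogeneous group $G$ (see \cite{FS}). We identify $G$ with $\R^n$ by exponential coordinates, and we write its automorphic dilations as $t\circ y=(t^{a_1}y_1,\dots,t^{a_n}y_n)$, $a_j>0$. Let $S\subset G$ be an embedded hypersurface, and let $d\sigma=\psi\,dS$ with $0\le\psi\in C_c^\infty(S)$, $\psi\not\equiv0$. Set
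\[
\cA f(g,t)=\int f(g\cdot(t\circ y))\,d\sigma(y),\qquad \cM f(g)=\sup_{t>0}|\cA f(g,t)|.
\]
This operator has been studied for Kor\'anyi spheres \cite{C,F,Sr} and for hypersurfaces with nonvanishing rotational curvature \cite{Sch}. For lacunary dilations there is a general theorem of Govindan Sheri, Hickman and Wright \cite{GHW}. Horizontal spheres, which have higher codimension (see \cite{MS,RS,R}), are not treated here.

The right-invariant vector fields, together with $D=\sum_ja_jy_j\partial_j$, span a Lie algebra of dimension $n+1$. It is the Lie algebra of the group of maps $y\mapsto g\cdot(t\circ y)$. For $y\in S$, let $\fs_y$ consist of those elements which are tangent to $S$ to infinite order at $y$. If $S$ is connected and real analytic, then $\fs_y$ is the algebra $\fs$ of elements tangent to $S$ everywhere.

\begin{thm}\label{thm:group}
Let $S$ be connected and real analytic. Then $\cM$ is bounded on $L^p(G)$ for some $p<\infty$ if and only if $D\in\fs$ or $\dim\fs\le n-2$.
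\end{thm}

As an illustration, take the Heisenberg group, where the third coordinate of $y\cdot y'$ is $y_3+y_3'+y_1y_2'-y_2y_1'$. The plane $y_3=1$ has $\dim\fs=1$, so its maximal operator is bounded for large $p$. The curved surface $y_3=1+y_1y_2$ has $\dim\fs=2$ and $D\notin\fs$, so its maximal operator is unbounded for all $p<\infty$.

For smooth hypersurfaces we have the following. Its case $q=2$ is the analogue of Stein's conjecture on $G$.

\begin{thm}\label{thm:stein}
Let $S$ be smooth, with $\dim\fs_y\le n-2$ for all $y\in\supp\psi$. Then $\cM$ is bounded on $L^p(G)$ for all sufficiently large $p$. Suppose in addition that, for some $2\le q<\infty$,
\begin{equation}\label{critical}
\|\cA f(\cdot,1)\|_{L^q(\mathcal K)}\le C_{s,\mathcal K}\|f\|_{W^{-s,q}(\R^n)}
\end{equation}
for all $s<1/q$ and all compact sets $\mathcal K$. Then $\cM$ is bounded on $L^p(G)$ for $p>q$.
\end{thm}

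This contains the maximal theorems of \cite{O}. Indeed, let $G=\R^n$ with isotropic dilations, and let $S$ be the graph of a function $\gamma$ vanishing to order exactly $k\ge2$ at $0$. The normal components $1$, $\partial_j\gamma$ (for a suitable $j$) and $u\cdot\nabla\gamma-\gamma$ vanish to orders $0$, $k-1$ and $k$. Hence $\dim\fs_0\le n-2$.

All the positive results come from one local smoothing estimate, which involves no curvature. Let $P_\lambda$, $\lambda=1,2,4,\dots$, be inhomogeneous Littlewood--Paley projections in the last variable of $\R^n$. For an amplitude $a_z$, put
\[
\cR f(z)=\int_{Q_0}f(u,\phi_z(u))\,a_z(u)\,du.
\]

\begin{thm}\label{thm:main}
Let $(Z,\mu)$ be a finite measure space. Let $\phi_z$ and $a_z$ depend measurably on $z\in Z$ and range over a bounded subset of $C^\infty(Q_0)$. Let $\alpha>0$ and $0<\theta<1$, and suppose that
\begin{equation}\label{frostman}
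\mu\big(\{z:\textstyle\sup_Q|\phi_z-h|\le\delta\}\big)\le A\delta^\alpha
\end{equation}
for all $0<\delta<1$, all cubes $Q\subset Q_0$ of side $\delta^\theta$, and all $h\in C(Q)$. Then there is $p_0=p_0(n,\alpha,\theta)$ such that, for $p_0\le p<\infty$ and $\epsilon>0$,
\[
\|\cR P_\lambda f\|_{L^p(\mu)}\le C\lambda^{\frac{1-\alpha}{p}+\epsilon}\|f\|_{L^p(\R^n)}.
\]
The constant depends only on $n,p,\epsilon,\alpha,\theta,A,\mu(Z)$ and the bounded set.
\end{thm}

The exponent $(1-\alpha)/p$ cannot be improved, as one sees from a bump adapted to the $\lambda^{-1}$-neighborhood of a single graph. The same example nearly decides the Problem for an arbitrary smooth family. Define the \emph{index} $\fh$ of the family to be the supremum of those $\alpha\ge0$ for which there are $0<\theta<1$ and $A$ with
\begin{equation}\label{index}
\big|\{x\in X:\textstyle\sup_Q|\phi_{x,t}-h|\le\delta\text{ for some }t\in T\}\big|\le A\delta^\alpha
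\end{equation}
for all $\delta,Q,h$ as in Theorem \ref{thm:main}.

\begin{cor}\label{cor:index}
If $\fh>1$, then $\fM$ is bounded from $L^p(\R^n)$ to $L^p(X)$ for all sufficiently large $p$. If $\fh<1$, it is unbounded for every $p<\infty$.
\end{cor}

We do not decide the borderline case $\fh=1$ when the rank is not constant. Nor do we find the optimal exponent in the statements which concern large $p$.

Our starting point is the scheme of Oh \cite{O}. He extracts a gain at a large exponent from a single direction of the hypersurface, by iterating a decoupling inequality along Taylor approximations. The remaining directions are summed trivially, and interpolation with a critical estimate then lowers the exponent.

In our setting a straight direction need not carry any gain. For the translates of a paraboloid in $\R^n$, $n\ge3$, the rank is $n$, but it drops to $2$ on every line in $Q_0$. We therefore work on small cubes, replace each $\phi_z$ by a Taylor polynomial, and slice along a curve on which different polynomials stay different. The whole dependence on $z$ is then recorded by a measure on the space of polynomials in one variable, where decoupling for the moment curve applies. Polynomial approximation of smooth curves was used in a related way by Zahl \cite{Z}. The estimate for polynomials, Theorem \ref{thm:poly} below, is closely related to the decoupling arguments of Gan--Guo--Wang \cite{GGW} and Chen--Guo--Yang \cite{CGY}.

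\subsection*{Organization of the paper}
In Section \ref{sec:red} we deduce Corollary \ref{cor:index} and all the boundedness statements from Theorem \ref{thm:main}. The unboundedness statements in Theorems \ref{thm:rank} and \ref{thm:group} are proved in Section \ref{sec:low}. Section \ref{sec:slice} reduces Theorem \ref{thm:main} to Theorem \ref{thm:poly}, whose proof occupies Section \ref{sec:dec}.

\section{Reduction to local smoothing}\label{sec:red}

Throughout this section we assume Theorem \ref{thm:main}.

\subsection*{Notation}
We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the exponents and on the fixed geometric data, but not on functions or scales. We repeatedly use Bernstein's inequality
\begin{equation}\label{bernstein}
\|\partial_n^jP_\lambda f(u,\cdot)\|_{L^\infty(\R)}\lesssim\lambda^{j+1/p}\|f(u,\cdot)\|_{L^p(\R)},\qquad j=0,1.
\end{equation}

\subsection{Proof of Corollary \ref{cor:index}}
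Let $\fh>1$, and choose $\alpha>1$ and $\theta$ for which \eqref{index} holds. Let $a_z(u)$ be any amplitude which is smooth in $(z,u)$. For a measurable function $t(x)$, apply Theorem \ref{thm:main} to the family $\phi_{x,t(x)}$, with $Z=X$ and Lebesgue measure. The constant is independent of the choice of $t(x)$. So for every large $p$ there is $c>0$ such that
\begin{equation}\label{gain}
\big\|\sup_{t\in T}|\cR P_\lambda f(\cdot,t)|\big\|_{L^p(X)}\lesssim\lambda^{-c}\|f\|_p.
\end{equation}
Taking $a_z\equiv1$ and summing in $\lambda$ gives the first assertion.

Conversely, suppose that $\fM$ is bounded for some $p<\infty$. Let $Q$ have side $\ell$, and test $\fM$ on a continuous majorant of the indicator of $\{(u,y_n):u\in Q,\ |y_n-h(u)|\le\delta\}$. We find that the left side of \eqref{index} is $O(\delta\ell^{-(n-1)(p-1)})$. Setting $\ell=\delta^\theta$ and letting $\theta\to0$, we get $\fh\ge1$. \qed

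\subsection{Rank and index}
Theorem \ref{thm:rank}(i) follows from Corollary \ref{cor:index} and the next lemma. In the lemma we allow $m=0$.

\begin{lem}\label{lem:rank}
If $r\ge r_0$ on $X\times T\times Q_0$, then $\fh\ge r_0-m$.
\end{lem}

\begin{proof}
At each point we can select $r_0$ of the functions $\partial_u^\beta\phi$ and $r_0$ of the coordinates of $z$ so that the corresponding Jacobian is nonzero. By compactness, there are an integer $k$ and a partition of $X\times T$ into finitely many boxes $Z'$ with the following property. For each $Z'$ and each $u_0\in Q_0$, there is a set of $r_0$ coordinates such that
\begin{equation}\label{jets}
|z-z'|\lesssim\max_{|\beta|\le k}|\partial^\beta(\phi_z-\phi_{z'})(u_0)|
\end{equation}
whenever $z,z'\in Z'$ differ only in these coordinates.

Let $Q$ have center $u_0$ and side $\ell$, and put $Z(\delta)=\{z:\sup_Q|\phi_z-h|\le\delta\}$. Take $z,z'\in Z(\delta)$ as in \eqref{jets}. The $C^{k+1}$ norm of $\phi_z-\phi_{z'}$ is $O(|z-z'|)$. Hence its Taylor polynomial of degree $k$ at $u_0$ is $O(\delta+\ell^{k+1}|z-z'|)$ on $Q$. By equivalence of norms on polynomials and \eqref{jets},
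\[
|z-z'|\lesssim\ell^{-k}\delta+\ell|z-z'|.
\]
For small $\ell$ the last term can be absorbed, and Fubini's theorem gives $|Z(\delta)|\lesssim(\ell^{-k}\delta)^{r_0}$.

If $(x,t)\in Z(\delta)$, then $(x,t')\in Z(C\delta)$ for all $t'\in T$ with $|t'-t|\le\delta$. With $\ell=\delta^\theta$, the left side of \eqref{index} is therefore
\[
\lesssim\delta^{-m}|Z(C\delta)|\lesssim\delta^{r_0-m-kr_0\theta}
\]
for small $\delta$. For the remaining $\delta$ this bound is trivial. Since $\theta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:p>2}}
By Lemma \ref{lem:rank}, \eqref{gain} holds for large $p$. We claim that for every smooth amplitude and $\lambda\ge2$,
\begin{equation}\label{L2}
\|\cR P_\lambda f\|_{L^2(X\times T)}\lesssim\lambda^{-1/2}\|f\|_2.
\end{equation}

To prove this, localize $z$ by a smooth cutoff $\chi$ of small support, and restrict $u$ to a small cube. We may suppose that the hypothesis holds there with $j=1$. By Minkowski's inequality we may freeze $u_2,\dots,u_{n-1}$, and we write $\phi=\phi(z,s)$, $a=a(z,s)$ with $s=u_1$. By Plancherel's theorem in the last variable, it is enough to show that
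\[
K(s,\eta;s',\eta')=\int e^{i(\eta\phi(z,s)-\eta'\phi(z,s'))}a(z,s)\overline{a(z,s')}\chi(z)\,dz,\qquad|\eta|,|\eta'|\sim\lambda,
\]
is the kernel of an operator of norm $O(\lambda^{-1})$ on $L^2$. By hypothesis, the gradient of the phase has size $\sim|\eta-\eta'|+\lambda|s-s'|$. Its higher derivatives are bounded by a multiple of the same quantity. Thus $|K|\lesssim(1+|\eta-\eta'|+\lambda|s-s'|)^{-3}$, and Schur's test gives \eqref{L2}.

Now take $a_z\equiv1$. Applying \eqref{L2} to $\partial_nP_\lambda f$ with the amplitude $\partial_t\phi$, we get $\|\partial_t\cR P_\lambda f\|_2\lesssim\lambda^{1/2}\|f\|_2$. The elementary inequality
\begin{equation}\label{sobolev}
\sup_{T}|F|^q\lesssim\int_T|F|^q\,dt+\int_T|F|^{q-1}|F'|\,dt
\end{equation}
then gives \eqref{gain} for $p=2$ with $c=0$. By interpolation, \eqref{gain} holds with some $c>0$ for each $2<p<\infty$. It remains to sum in $\lambda$. \qed

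\subsection{Local estimates on a homogeneous group}\label{sec:local}
Let $y_0\in S$, and let $z=(g,t)$ range over $X\times[1,b]$. Here $X$ is a small cube about the identity $e$, and $b>1$ is close to $1$. After an affine change of the coordinates $y$, the part of $g\cdot(t\circ S)$ near $y_0$ is the graph of a function $\phi_z$ over $Q_0$. We arrange that $y_0$ lies over the center $u_0$ of $Q_0$.

Let $Y$ be an element of the Lie algebra from the introduction. The derivative of $\phi_z$ in the direction $Y$ at $z=(e,1)$ is the restriction to $S$ of $Y(y_n-\phi_{e,1}(y_1,\dots,y_{n-1}))$. Therefore
\begin{equation}\label{grouprank}
r((e,1),u_0)=n+1-\dim\fs_{y_0}.
\end{equation}
After shrinking the neighborhoods, the rank is at least this number throughout. If $\psi$ is supported sufficiently near $y_0$, and $X$ and $b-1$ are small enough, then $\cA f=\cR f$ with an amplitude vanishing near $\partial Q_0$.

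Let $\Delta_\Lambda$, $\Lambda=1,2,4,\dots$, be inhomogeneous Littlewood--Paley projections in all variables of $\R^n$, and put $\cM_0f(g)=\sup_{1\le t\le b}|\cA f(g,t)|$.

\begin{prop}\label{prop:local}
Assume one of the following.
\begin{enumerate}
\item[(a)] $\dim\fs_y\le n-2$ for all $y\in\supp\psi$.
\item[(b)] $S$ is connected and real analytic, $D\in\fs$, and $\dim\fs\le n-1$.
\end{enumerate}
If $X$ and $b-1$ are small enough, then for every large $p$ there is $0<c<1$ such that
\begin{equation}\label{local}
\|\cM_0\Delta_\Lambda f\|_{L^p(X)}\lesssim\Lambda^{-c}\|f\|_p.
\end{equation}
Under \textup{(a)} and \eqref{critical}, the same is true for every $q<p<\infty$.
\end{prop}

\begin{proof}
For the first assertion we may assume, by a partition of unity, that $\cA=\cR$ as above. In case (a) the rank is at least $3$ and $m=1$. In case (b) the function $\phi_{g,t}$ does not depend on $t$ and the rank is at least $2$, so we can use Lemma \ref{lem:rank} with $m=0$. In both cases $\fh\ge2$, and \eqref{gain} holds for large $p$. This takes care of the terms $P_\lambda\Delta_\Lambda f$ with $\lambda>\Lambda^{1/4}$.

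Let $P=\sum_{\lambda\le\Lambda^{1/4}}P_\lambda$. The case $\Lambda=1$ is trivial. For $\Lambda\ge2$, write $\Delta_\Lambda f=\Lambda^{-1}\sum_j\partial_jf_j$ with $\|f_j\|_p\lesssim\|f\|_p$. For $j<n$ we have
\[
(\partial_jF)(u,\phi_z(u))=\partial_{u_j}\big[F(u,\phi_z(u))\big]-\partial_j\phi_z(u)\,(\partial_nF)(u,\phi_z(u)).
\]
We use this with $F=Pf_j$ and integrate by parts in $u$. By \eqref{bernstein}, $|\cR(\partial_jPf_j)|\lesssim\Lambda^{1/2}\|f\|_p$ for all $j\le n$. So $|\cR P\Delta_\Lambda f|\lesssim\Lambda^{-1/2}\|f\|_p$, and \eqref{local} follows.

Next assume \eqref{critical}. We have
\[
\cA f(s\circ g,st)=\cA\big(f(s\circ\cdot)\big)(g,t),\qquad s>0.
\]
Hence \eqref{critical} holds for $\cA f(\cdot,t)$ uniformly in $1\le t\le b$. Differentiating the identity at $s=1$ gives $t\partial_t\cA f=\cA(Df)-D\cA f$. Now $D$ is a combination of right-invariant vector fields with polynomial coefficients, and these vector fields commute with $\cA$. Also, only the values of $f$ on a compact set are involved. So for $0<s<1/q$,
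\[
\|\cA\Delta_\Lambda f\|_{L^q(X\times[1,b])}+\Lambda^{-1}\|\partial_t\cA\Delta_\Lambda f\|_{L^q(X\times[1,b])}\lesssim\Lambda^{-s}\|f\|_q.
\]
By \eqref{sobolev}, $\|\cM_0\Delta_\Lambda f\|_{L^q(X)}\lesssim\Lambda^\epsilon\|f\|_q$ for every $\epsilon>0$. Interpolation with the estimate for large $p$ completes the proof.
\end{proof}

\subsection{Summation over scales}
The passage to all $t>0$ is a Littlewood--Paley argument of a standard kind; compare \cite{MS}. For a function $\omega$ on $G$, let $\omega_s(y)=s^{-\sum a_j}\omega(s^{-1}\circ y)$.

\begin{lem}\label{lem:global}
If \eqref{local} holds for some $2\le p<\infty$ and $0<c<1$, then $\cM$ is bounded on $L^p(G)$.
\end{lem}

\begin{proof}
Let $V_i$ be the left-invariant vector field which equals $\partial_i$ at $e$. Choose $\chi\in C_c^\infty$ with $\cM_0F=\cM_0(\chi F)$ on $X$ for all $F$, and let $\mathcal K=\supp\chi$. For $F=\varepsilon V_ih$ with $0<\varepsilon\le1$, we have
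\[
\|\Delta_\Lambda(\chi F)\|_p\lesssim\min\{\|F\|_{L^p(\mathcal K)},\ \varepsilon\Lambda\|h\|_{L^p(\mathcal K)}\}.
\]
Since $\Delta_\Lambda=\sum_{\Lambda'\sim\Lambda}\Delta_{\Lambda'}\Delta_\Lambda$, summing \eqref{local} in $\Lambda$ gives
\[
\|\cM_0F\|_{L^p(X)}\lesssim\varepsilon^c\big(\|F\|_{L^p(\mathcal K)}+\|h\|_{L^p(\mathcal K)}\big).
\]
Apply this to all left translates of $h$, raise to the power $p$, and integrate over the translations. We obtain
\begin{equation}\label{cancel}
\|\cM_0(\varepsilon V_ih)\|_{L^p(G)}\lesssim\varepsilon^c\big(\|\varepsilon V_ih\|_p+\|h\|_p\big).
\end{equation}

Write $D=\sum_iq_iV_i$, where the $q_i$ are polynomials vanishing at $e$. The constant $1$ is not in their span. So there is $\varphi\in C_c^\infty$ with $\int\varphi=1$ such that each $\omega^i=q_i\varphi$ has integral zero. The $V_i$ are divergence free, whence
\[
-s\partial_s\varphi_s=(\operatorname{div}(\varphi D))_s=\sum_i(V_i\omega^i)_s.
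\]
For $f\in C_c^\infty$ and $j\in\Z$ this yields
\[
f=f*\varphi_{b^j}+\sum_i\int_0^1f*(V_i\omega^i)_{b^js}\,\frac{ds}{s}.
\]

We use this decomposition when $b^j\le t\le b^{j+1}$. The contribution of the first term is dominated by the Hardy--Littlewood maximal function of $f$ on $G$. For the other terms, note that $f*(V_i\omega^i)_s=s^{a_i}V_i(f*\omega^i_s)$. By \eqref{cancel} and dilation,
\[
\Big\|\sup_{b^j\le t\le b^{j+1}}\big|\cA\big(f*(V_i\omega^i)_{b^js}\big)(\cdot,t)\big|\Big\|_p\lesssim s^{ca_i}\big(\|f*(V_i\omega^i)_{b^js}\|_p+\|f*\omega^i_{b^js}\|_p\big).
\]
If $\omega\in C_c^\infty$ has integral zero and $p\ge2$, then $\sum_j\|f*\omega_{b^js}\|_p^p\lesssim\|f\|_p^p$ uniformly in $s$. This follows by interpolation between the usual $L^2$ square function estimate (see \cite{FS}) and the trivial $L^\infty$ estimate. We bound the supremum over $j$ by the $\ell^p$ norm and integrate in $s$, which proves the lemma.
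\end{proof}

Proposition \ref{prop:local} and Lemma \ref{lem:global} prove Theorem \ref{thm:stein}. They also prove the sufficiency in Theorem \ref{thm:group}, except when $D\in\fs$ and $\dim\fs=n$.

In that case the right-invariant fields in $\fs$ correspond to a dilation invariant subgroup $H$ of codimension one, and $S$ is an open subset of a coset of $H$. Such a subgroup is normal. The field induced by $D$ on $G/H\cong\R$ vanishes only at the origin, so $S\subset H$. Thus $\cM$ is dominated by the Hardy--Littlewood maximal operator of $H$ acting on each coset $gH$. It is therefore bounded for $p>1$.

\section{Families of low rank}\label{sec:low}

We use the Venetian blind construction, which goes back to Besicovitch and Davies (see \cite{Fa}). We include the proof of the version that we need.

\begin{lem}\label{lem:blind}
For each $\eta>0$ there are a compact set $K\subset\R^2$ and a bounded open set $U\supset K$ such that
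\begin{align}
\{w_0-\kappa w_1:w\in K\}&\supset[-\tfrac12,\tfrac12]&&\text{for }|\kappa|\le\tfrac12,\label{cover}\\
|\{w_1+\beta w_0:w\in U\}|&\le\eta&&\text{for }|\beta|\le1.\label{small}
\end{align}
\end{lem}

\begin{proof}
Let $N>16/\eta$ be an integer, and let $\beta_j=-1+j/N$ for $0\le j\le2N$. Call $\{w+\tau(1,-\beta_j):|\tau|\le l\}$ a $j$-segment of width $2l$. Its image under $w_0-\kappa w_1$ has length $2l(1+\kappa\beta_j)$. Its image under $w_1+\beta w_0$ has length $2l|\beta-\beta_j|$.

Let $K_0$ be the $0$-segment of width $2$ centered at the origin. It satisfies \eqref{cover}. Suppose that $K_j$ is a finite union of $j$-segments of total width $2(1+1/N)^j<15$. Choose a bounded open set $U_j\supset K_j$, contained in $U_{j-1}$ if $j\ge1$, such that
\[
|\{w_1+\beta w_0:w\in U_j\}|\le16/N\qquad\text{for }|\beta-\beta_j|\le1/N.
\]
If $j<2N$, cut $K_j$ into short segments. Replace each of them by the concentric $(j+1)$-segment whose width is $1+1/N$ times as large, and let $K_{j+1}$ be the union. If the pieces are short enough, then $K_{j+1}\subset U_j$. Moreover, $(1+1/N)(1+\kappa\beta_{j+1})\ge1+\kappa\beta_j$ for $|\kappa|\le1/2$, so \eqref{cover} is preserved. We take $K=K_{2N}$ and $U=U_{2N}$.
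\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}\textup{(ii)}]
The indicator of an open set is an increasing limit of functions in $C_c$. So it is enough to find a constant $c>0$ and bounded open sets $E$ for which $|\{x:\fM1_E(x)\ge c\}|/|E|$ is arbitrarily large.

The points $z$ at which the functions $\partial_{t_j}\phi_z$ are independent form a nonempty open set. Choose $z_0=(x_0,t_0)$ in this set and in the interior of $X\times T$, with $r$ as large as possible. Then $r$ is constant near $z_0$, and $r\in\{m,m+1\}$. Choose an interior point $u_0$ of $Q_0$ with $\partial_{t_1}\phi(z_0,u_0)\ne0$.

Select $r$ Taylor coefficients of $\phi_z-\phi_{z_0}$ at $u_0$ whose gradients in $z$ are independent at $z_0$. They define a submersion $w(z)\in\R^r$ with $w(z_0)=0$. Near $z_0$, the gradient of any other coefficient lies in the span of these gradients, so that coefficient is constant on the fibers of $w$. By analyticity,
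\[
\phi_z(u)=\Phi(w(z),u)
\]
for $z$ near $z_0$, with $\Phi$ smooth. The vectors $\partial_{t_j}w(z_0)$, $1\le j\le m$, are independent.

If $r=m$, then for every $x$ near $x_0$ there is $t$ with $w(x,t)=0$, that is, with $\phi_{x,t}=\phi_{z_0}$. Thin neighborhoods of the graph of $\phi_{z_0}$ are then the required sets.

Let $r=m+1$. Choose linear coordinates $w=(w_0,\dots,w_m)$ in which $\partial_{t_j}w(z_0)$ is the basis vector $e_j$ for $1\le j\le m$, and put $b_i(u)=\partial_{w_i}\Phi(0,u)$. Then $b_1(u_0)\ne0$. After subtracting a multiple of $e_1$ from $e_0$, we may assume that $b_0(u_0)=0$. Fix an open cube $Q\ni u_0$ on which $|b_0|\le|b_1|$ and $|b_1|\sim1$.

By the implicit function theorem, for $x$ near $x_0$ the set $\{w(x,t):t\in T\}$ contains a curve
\[
\big(\xi(x)+\kappa(x)\rho+O(\rho^2),\ \rho,\ 0,\dots,0\big),\qquad|\rho|\le\rho_0,
\]
where $\xi,\kappa$ are smooth and $\xi(x_0)=\kappa(x_0)=0$. Since $w$ is a submersion and $\nabla_tw_0(z_0)=0$, we have $\nabla\xi(x_0)=\nabla_xw_0(z_0)\ne0$. Fix a ball $B\ni x_0$ on which all this holds and $|\kappa|\le1/2$. For small $\delta$, the set $X_\delta=\{x\in B:|\xi(x)|\le\delta/2\}$ has measure $\gtrsim\delta$.

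Given $\eta$, take $K$ and $U$ from Lemma \ref{lem:blind}, and define the open set
\[
E=\big\{\big(u,\ \phi_{z_0}(u)+\delta(b_0(u)v_0+b_1(u)v_1)\big):u\in Q,\ v\in U\big\}.
\]
By \eqref{small}, $|E|\lesssim\delta\eta$. Let $x\in X_\delta$. By \eqref{cover}, there is $v\in K$ with $v_0-\kappa(x)v_1=\xi(x)/\delta$. Taking $\rho=\delta v_1$, we find $t$ with $w(x,t)=(\delta v_0,\delta v_1,0,\dots,0)+O(\delta^2)$. Hence
\[
\phi_{x,t}(u)=\phi_{z_0}(u)+\delta(b_0(u)v_0+b_1(u)v_1)+O(\delta^2).
\]
Since $|b_1|\sim1$ on $Q$, the error can be absorbed by changing $v_1$ by $O(\delta)$. So if $\delta$ is small in terms of $\eta$, the graph of $\phi_{x,t}$ over $Q$ lies in $E$. Thus $\fM1_E\ge|Q|$ on $X_\delta$, while $|X_\delta|/|E|\gtrsim1/\eta$.
\end{proof}

\begin{proof}[Proof of the necessity in Theorem \ref{thm:group}]
Suppose that $D\notin\fs$ and $\dim\fs\ge n-1$. Let $\phi$ be the analytic family of Section \ref{sec:local} at a point $y_0$ with $\psi(y_0)>0$, defined on sufficiently small neighborhoods. Then $\fM f\lesssim\cM|f|$ on $X$.

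Composing the map $y\mapsto g\cdot(t\circ y)$ on the right with the flow of an element of $\fs$ does not change $\phi_{g,t}$. So $r\le n+1-\dim\fs\le2$ everywhere. Since $D\notin\fs$ and $S$ is connected and analytic, $\partial_t\phi_{e,1}$ does not vanish identically. Theorem \ref{thm:rank}(ii) now applies with $m=1$.
\end{proof}

\section{Reduction to polynomial curves}\label{sec:slice}

For $v=(v_0,v')\in\R\times\R^k$, put $\pi_v(s)=v_0+v_1s+\dots+v_ks^k$. Fix a Schwartz function $\Psi$ on $\R^k$ whose Fourier transform has compact support. For a function $f$ on $[0,1]\times\R$, define
\[
\cT f(v)=\Psi(v')\int_0^1f(s,\pi_v(s))\,ds.
\]
We say that $f$ has frequency $\lambda$ if the Fourier transform of each $f(s,\cdot)$ is supported in $\{\lambda/2\le|\eta|\le2\lambda\}$. No regularity in $s$ is assumed.

\begin{thm}\label{thm:poly}
Let $k\ge1$, $k(k+1)\le p<\infty$ and $\epsilon>0$. If $f$ has frequency $\lambda\ge1$, then
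\[
\|\cT f\|_{L^p(\R^{k+1})}\lesssim\lambda^{-\frac kp+\epsilon}\|f\|_{L^p([0,1]\times\R)}.
\]
\end{thm}

In this section we deduce Theorem \ref{thm:main} from Theorem \ref{thm:poly}. We first allow general measures on the coefficients. The Fourier transform of $\cT f$ is supported in a ball of radius $O(\lambda)$. Therefore
\[
|\cT f|^p\lesssim|\cT f|^p*\lambda^{k+1}(1+\lambda|\cdot|)^{-k-2}.
\]
Let $c_0>0$ be fixed, and let $\nu$ be a measure on $\R^{k+1}$ which gives mass at most $A\lambda^{-\alpha}$ to every ball of radius $c_0/\lambda$. Integrating against $\nu$ and using Theorem \ref{thm:poly}, we obtain
\begin{equation}\label{fractal}
\int|\cT f|^p\,d\nu\lesssim\lambda^{k+1-\alpha}\|\cT f\|_p^p\lesssim\lambda^{1-\alpha+\epsilon p}\|f\|_p^p.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
Choose an integer $N$ with $\theta(N+1)\ge2$, and set
\[
k=(N+1)^{n-1},\qquad p_0=\max\{k(k+1),\alpha/\theta\}.
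\]
By \eqref{bernstein} we may assume that $\lambda$ is large. Write $\delta=1/\lambda$ and $F=P_\lambda f$. Partition $Q_0$ into cubes $Q=u_Q+\ell Q_0$ of side $\ell=1/\lfloor\delta^{-\theta}\rfloor$, so that $\delta^\theta\le\ell\le2\delta^\theta$.

Let $\Pi_{z,Q}$ be the Taylor polynomial of degree $N$ of $u\mapsto\phi_z(u_Q+\ell u)$ at $0$. Its coefficients are $O(1)$, and for $u\in Q_0$,
\begin{equation}\label{taylor}
\phi_z(u_Q+\ell u)=\Pi_{z,Q}(u)+O(\delta^2),\qquad a_z(u_Q+\ell u)=a_z(u_Q)+O(\delta^\theta).
\end{equation}
Put $F_Q(u,y)=1_{Q_0}(u)F(u_Q+\ell u,y)$ and
\[
I_Q(z)=\int F_Q(u,\Pi_{z,Q}(u))\,du.
\]
By \eqref{taylor} and \eqref{bernstein},
\[
|\cR F(z)|\lesssim\sum_Q|Q|\,|I_Q(z)|+\lambda^{\frac1p-\theta}\|f\|_p.
\]
The last term is acceptable because $\theta\ge\alpha/p$. Note that $\sum_Q|Q|=1$ and $\sum_Q|Q|\,\|F_Q\|_p^p\lesssim\|f\|_p^p$. By Jensen's inequality, it therefore suffices to show that
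\begin{equation}\label{cube}
\int|I_Q|^p\,d\mu\lesssim\lambda^{1-\alpha+\epsilon p}\|F_Q\|_p^p
\end{equation}
uniformly in $Q$.

We slice along the translates of the curve
\[
\gamma(s)=\big(s,\,s^{N+1},\,s^{(N+1)^2},\dots,s^{(N+1)^{n-2}}\big).
\]
Let $\Omega=\{0\}\times[-1,1]^{n-2}$, which is a single point if $n=2$. The map $(\omega,s)\mapsto\omega+\gamma(s)$ on $\Omega\times[0,1]$ is injective and measure preserving, and its range contains $Q_0$. Define $v(z,\omega)\in\R^{k+1}$ and $F_{Q,\omega}$ by
\[
\pi_{v(z,\omega)}(s)=\Pi_{z,Q}(\omega+\gamma(s)),\qquad F_{Q,\omega}(s,y)=F_Q(\omega+\gamma(s),y).
\]
Then $F_{Q,\omega}$ has frequency $\lambda$, and
\[
I_Q(z)=\int_\Omega\int_0^1F_{Q,\omega}(s,\pi_{v(z,\omega)}(s))\,ds\,d\omega.
\]
The vectors $v(z,\omega)$ lie in a fixed bounded set. We choose $\Psi$ so that $|\Psi(v')|\ge1$ on that set.

By uniqueness of expansions in base $N+1$, distinct monomials of degree at most $N$ restrict to distinct powers of $s$ on $\gamma$. Translation by $\omega\in\Omega$ is an automorphism of the space of polynomials of degree at most $N$, with uniformly bounded inverse. Consequently
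\[
\sup_{Q_0}|\Pi_{z,Q}-\Pi_{z',Q}|\lesssim|v(z,\omega)-v(z',\omega)|.
\]
Together with \eqref{taylor}, this shows the following for a small constant $c_0$. If $v(z,\omega)$ and $v(z',\omega)$ lie in one ball of radius $c_0\delta$, then $\sup_Q|\phi_z-\phi_{z'}|\le\delta$.

The cube $Q$ contains a cube of side $\delta^\theta$. By \eqref{frostman}, the push-forward of $\mu$ under $v(\cdot,\omega)$ therefore gives mass at most $A\delta^\alpha$ to every ball of radius $c_0\delta$. From H\"older's inequality in $\omega$ and \eqref{fractal}, we get
\[
\int|I_Q|^p\,d\mu\lesssim\lambda^{1-\alpha+\epsilon p}\int_\Omega\|F_{Q,\omega}\|_p^p\,d\omega=\lambda^{1-\alpha+\epsilon p}\|F_Q\|_p^p.
\]
This is \eqref{cube}. \qed

\section{Proof of Theorem \ref{thm:poly}}\label{sec:dec}

We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} (see also \cite{GLYZ}). The exponents above $l(l+1)$ are obtained from the critical one by interpolation with $L^\infty$.

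\begin{thm}[\cite{BDG}]\label{thm:BDG}
Let $l\ge1$, $l(l+1)\le p<\infty$ and $\epsilon>0$. Partition $[0,1]$ into $K$ intervals $J$ of length $1/K$. Suppose that $H_J$ is a Schwartz function on $\R^l$ whose Fourier transform is supported in the $K^{-l}$-neighborhood of $\{(\tau,\dots,\tau^l):\tau\in J\}$. Then
\[
\Big\|\sum_JH_J\Big\|_p\le C_{l,p,\epsilon}K^{\frac12-\frac{l(l+1)}{2p}+\epsilon}\Big(\sum_J\|H_J\|_p^2\Big)^{\frac12}.
\]
\end{thm}

Fix an integer $L\ge2(k+1)/\epsilon$ with $L>k+1$, and set
\[
K=\lfloor\lambda^{1/L}\rfloor,\qquad M=L-k-1.
\]
We may assume that $\lambda$, and hence $K$, is large. Split the frequency range of $f$ smoothly into $O(K^{k+1})$ intervals of length $\lambda K^{-k-1}$. The corresponding multipliers are uniformly bounded on $L^p$. As in the argument of Pramanik and Seeger \cite{PS}, this splitting is paid for only once.

For the moment, then, assume that the Fourier transform of each $f(s,\cdot)$ is supported in
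\begin{equation}\label{narrow}
\{\eta:|\eta-\lambda_0|\le\lambda K^{-k-1}\},\qquad|\lambda_0|\sim\lambda.
\end{equation}
For an interval $I\subset[0,1]$, let
\[
F_I(v)=\frac{\Psi(v')}{|I|}\int_If(s,\pi_v(s))\,ds.
\]
Let $\mathcal I_i$ be the partition of $[0,1]$ into intervals of length $K^{-i}$, and put
\[
E_i=\Big(K^{-i}\sum_{I\in\mathcal I_i}\|F_I\|_p^p\Big)^{\frac1p}.
\]
Thus $E_0=\|\cT f\|_p$. Jensen's inequality and integration in $v_0$ show that $E_i\lesssim\|f\|_p$ for every $i$. The following proposition provides a gain at each scale.

\begin{prop}\label{prop:step}
Assume \eqref{narrow}. If $i\ge0$, $1\le l\le k$ and $il\le M$, then
\[
E_i\le C_{k,p,\epsilon}K^{\epsilon-\frac{l(l+1)}{2p}}E_{i+1}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:poly} assuming Proposition \ref{prop:step}]
For $0\le i\le M$, let $l_i$ be the largest $l\le k$ with $il\le M$. Then $l_i\ge1$, and
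\[
\sum_{i=0}^M\frac{l_i(l_i+1)}2=\sum_{j=1}^kj\cdot\#\{i\ge0:ij\le M\}\ge kM.
\]
Applying Proposition \ref{prop:step} at most $L$ times, we obtain
\[
\|\cT f\|_p\lesssim K^{\epsilon L-\frac{kM}p}E_{M+1}\lesssim\lambda^{\epsilon-\frac kp}K^{k+1}\|f\|_p
\]
under the assumption \eqref{narrow}. Here we used $K^L\sim\lambda$ and $k\le p$. Removing \eqref{narrow} costs another factor $O(K^{k+1})$. Since $K^{2(k+1)}\le\lambda^\epsilon$, the theorem follows with $2\epsilon$ in place of $\epsilon$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}
Let $I=[s_0,s_0+\rho]\in\mathcal I_i$, where $\rho=K^{-i}$. Expand
\[
\pi_v(s_0+\rho\tau)=\sum_{j=0}^ky_j\rho^j\tau^j.
\]
The map $v\mapsto y$ is linear and has determinant $1$. It sends $v'$ to $(y_1,\dots,y_k)$, and both it and its inverse are bounded uniformly in $s_0$. Freeze $y_0$ and $y_{l+1},\dots,y_k$, and use the variables
\[
\zeta_j=\lambda_0\rho^jy_j,\qquad1\le j\le l.
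\]

Fix $s=s_0+\rho\tau\in I$. As a function of $\zeta\in\R^l$, the quantity $\pi_v(s)$ equals $\lambda_0^{-1}\sum_{j\le l}\zeta_j\tau^j$ plus a constant. By \eqref{narrow}, the Fourier transform of $f(s,\pi_v(s))$ in $\zeta$ is therefore supported within $O(K^{-k-1})$ of the point $(\tau,\dots,\tau^l)$.

The factor $\Psi(v')$ is a Schwartz function of $\zeta$. Its Fourier transform is supported in a ball about the origin of radius $O((\lambda\rho^l)^{-1})$. This radius is $O(K^{-k-1})$, because $\lambda\rho^l\ge K^{L-M}=K^{k+1}$.

Since $K$ is large, it follows that the $K$ functions $F_J$ with $J\in\mathcal I_{i+1}$, $J\subset I$, satisfy the hypothesis of Theorem \ref{thm:BDG} in the variable $\zeta$. We have $F_I=K^{-1}\sum_{J\subset I}F_J$. So Theorem \ref{thm:BDG} and H\"older's inequality give
\[
\|F_I\|_{L^p(d\zeta)}\le CK^{\epsilon-\frac{l(l+1)}{2p}}\Big(K^{-1}\sum_{J\subset I}\|F_J\|_{L^p(d\zeta)}^p\Big)^{\frac1p}.
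\]
Raise this to the power $p$, integrate in the frozen variables, and return to the variable $v$. The same Jacobian appears on both sides. Averaging over $I\in\mathcal I_i$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{B} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. \textbf{47} (1986), 69--85.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. \textbf{184} (2016), 633--682.

\bibitem{CG} M. Chen and S. Guo, \emph{The dichotomy of Nikodym sets and local smoothing estimates for wave equations}, preprint, 2024.

\bibitem{CGY} M. Chen, S. Guo and T. Yang, \emph{A multi-parameter cinematic curvature}, preprint, 2023.

\bibitem{C} M. Cowling, \emph{On Littlewood--Paley--Stein theory}, Rend. Circ. Mat. Palermo, Suppl. \textbf{1} (1981), 21--55.

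\bibitem{Fa} K. J. Falconer, \emph{Sets with prescribed projections and Nikodym sets}, Proc. London Math. Soc. \textbf{53} (1986), 48--64.

\bibitem{F} V. Fischer, \emph{The spherical maximal function on the free two-step nilpotent Lie group}, Math. Scand. \textbf{99} (2006), 99--118.

\bibitem{FS} G. B. Folland and E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. \textbf{12} (2024).

\bibitem{GHW} A. Govindan Sheri, J. Hickman and J. Wright, \emph{Lacunary maximal functions on homogeneous groups}, arXiv:2305.04700.

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021), 1983--1998.

\bibitem{LLO} J. Lee, S. Lee and S. Oh, \emph{The elliptic maximal function}, J. Funct. Anal. \textbf{288} (2025).

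\bibitem{MS} D. M\"uller and A. Seeger, \emph{Singular spherical maximal operators on a class of two step nilpotent Lie groups}, Israel J. Math. \textbf{141} (2004), 315--340.

\bibitem{O} S. Oh, \emph{Maximal estimates for averages over degenerate hypersurfaces}, arXiv preprint, 2025.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

\bibitem{R} J. Ryu, \emph{Perturbed Nevo--Thangavelu maximal functions on two-step nilpotent groups}, arXiv:2611.28400.

\bibitem{RS} J. Ryu and A. Seeger, \emph{Spherical maximal functions on two step nilpotent Lie groups}, arXiv:2309.07725.

\bibitem{Sch} O. Schmidt, \emph{Maximaloperatoren zu Hyperfl\"achen in Gruppen vom homogenen Typ}, Diplomarbeit, Universit\"at Kiel, 1998.

\bibitem{So} C. D. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. \textbf{104} (1991), 349--376.

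\bibitem{SS1} C. D. Sogge and E. M. Stein, \emph{Averages of functions over hypersurfaces in $\R^n$}, Invent. Math. \textbf{82} (1985), 543--556.

\bibitem{SS2} C. D. Sogge and E. M. Stein, \emph{Averages over hypersurfaces. Smoothness of generalized Radon transforms}, J. Analyse Math. \textbf{54} (1990), 165--188.

\bibitem{Sr} R. Srivastava, \emph{On the Kor\'anyi spherical maximal function on Heisenberg groups}, Math. Ann. \textbf{388} (2024), 191--247.

\bibitem{S} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976), 2174--2175.

\bibitem{Z} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv preprint, 2023.

\end{thebibliography}

\end{document}
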